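\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\m{\mathfrak m}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fp{\mathfrak p}
\def\ep{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dlog}{dlog}
\def\hvol{\widehat{\vol}}

\begin{document}

\title{The minimizer of the normalized volume in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $X$ be a normal variety of dimension $n\ge2$ over an algebraically closed field $k$, let $\Delta$ be an effective $\Q$-divisor and let $x$ be a closed point. Assume that $K_X$ and $\Delta$ are both $\Q$-Cartier. To a real valuation $v$ centred at $x$, Li \cite{Li} attached the normalized volume
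\[
\hvol(v)=A_\Delta(v)^n\vol(v),
\]
where $A_\Delta$ is the log discrepancy. For klt singularities in characteristic zero he conjectured that $\hvol$ attains its minimum, at a valuation which is unique up to scaling. Existence was proved by Blum \cite{B} (cf.\ also \cite{X}) and uniqueness by Xu and Zhuang \cite{XZ} (cf.\ also \cite{BLQ}). We refer to \cite{Q} for a survey. These proofs use multiplier ideals or the minimal model program. As far as we know, both questions have remained open in characteristic $p>0$. In this paper we answer them for every $p$ and every $n$, without resolution of singularities (Theorem~\ref{main}).

We keep the strategy of \cite{XZ}, which derives uniqueness from two facts about a pair of valuations $v_1,v_2$. One is a convexity property of multiplicities, valid in any characteristic. The other is the inequality
\begin{equation}\label{eq0}
\lct(I)\le A_\Delta(v_1)+A_\Delta(v_2)
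\end{equation}
for ideals $I$ of finite colength generated by elements $g$ with $v_1(g)+v_2(g)\ge1$. In characteristic zero it comes from the summation formula for multiplier ideals. The same argument with test ideals bounds the $F$-pure threshold, which is in general smaller than $\lct(I)$. Most of our work goes into \eqref{eq0} (Theorem~\ref{sum}).

Let $R$ be the local ring at $x$. A divisorial valuation puts a norm on the Frobenius module $R^{1/p}$, and the degree of this normed module is a fixed multiple of the log discrepancy (\S\ref{frob}). This relates the Hilbert series of a filtration at $\ep$ and at $\ep/p$, and so controls its second term. In \S\ref{two} we bound that term from above for the filtration defined by $v_1+v_2$. In \S\ref{many} we bound it from below for filtrations defined by valuations which dominate $v_1+v_2$. Comparing the two bounds gives \eqref{eq0}. The role of resolution is played by an approximation theorem for the log discrepancy (\S\ref{disc}). That log discrepancies appear in second coefficients is familiar for finitely generated filtrations \cite{BHJ}, and the divisor class of $R^{1/p}$ is used in a similar way in Hilbert--Kunz theory \cite{HMM,Ku}.

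Since log resolutions are not available, we take klt to mean that the pair is log canonical and that every function has positive log canonical threshold, cf.\ \eqref{klt}. This covers the klt pairs which have a log resolution, as well as all strongly $F$-regular pairs \cite{HW}. We do not treat the case where only $K_X+\Delta$ is $\Q$-Cartier, and we do not prove that the minimizer is quasi-monomial.

\section{Notations and techniques from valuation theory}

This section fixes the setting and recalls the results that we quote.

From now on $k$ has characteristic $p>0$. We write $K$ for the function field of $X$ and $(R,\m)$ for the local ring at $x$. After shrinking, $X$ is affine, $\mathcal O_X(rK_X)$ has a generator $\sigma$ for some $r\ge1$, and $\Delta=c_\Delta\operatorname{div}(d)$ with $d\in\mathcal O(X)$ and $c_\Delta\ge0$. Valuations are real, non-trivial, and trivial on $k$. We put $v(\Delta)=c_\Delta v(d)$. A \emph{divisorial} valuation is a positive multiple $w=c\cdot\operatorname{ord}_E$, where $E$ is a prime divisor on a normal model $Y$. Its log discrepancies are
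\[
A(w)=c\,(1+\operatorname{ord}_E(\sigma)/r),\qquad A_\Delta(w)=A(w)-w(\Delta),
\]
with $\sigma$ seen as a rational section of $\mathcal O_Y(rK_Y)$. We denote by $\Div_x$ the set of divisorial valuations centred at $x$. For an $\m$-primary ideal $I$ we set
\[
\lct(I)=\inf_{w\in\Div_x}A_\Delta(w)/w(I).
\]

\emph{We always assume that the pair is log canonical}: $A_\Delta(w)\ge0$ for all divisorial $w$ with a centre on $X$. We call it \emph{klt at $x$} if moreover for each non-zero $g\in R$ there is a constant $c_g$ with
\begin{equation}\label{klt}
w(g)\le c_gA_\Delta(w)\qquad(w\in\Div_x).
\end{equation}

A \emph{filtration} is a decreasing, left continuous family $F=(F^s)_{s\in\R}$ of ideals of finite colength, with $F^s=R$ for $s\ll0$. It is \emph{admissible} if it defines the $\m$-adic topology. Its Hilbert series is
\[
Z_F(\ep)=\ep\int_\R \dim_k(R/F^s)\,e^{-\ep s}\,ds\qquad(\ep>0).
\]
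If $F^sF^t\subset F^{s+t}$ for all $s,t$, the following limits exist and agree \cite{Cu}:
\begin{equation}\label{mult}
e(F)=\lim_{s\to\infty}\frac{n!\dim_k(R/F^s)}{s^n}=\lim_{s\to\infty}\frac{e(F^s)}{s^n}=\lim_{\ep\to0}\ep^nZ_F(\ep).
\end{equation}
Here $e(F^s)$ is the Hilbert--Samuel multiplicity, and the last expression is an Abel mean of the first. For such $F$ put $w(F)=\lim w(F^s)/s$. Blum, Liu and Qi \cite{BLQ} proved that \emph{the saturation
\[
\tilde F^s=\{g\in R: w(g)\ge s\,w(F)\text{ for all }w\in\Div_x\}
\]
satisfies $e(\tilde F)=e(F)$.}

For $v$ centred at $x$, $\vol(v)$ is the multiplicity of $\fa_s(v)=\{g:v(g)\ge s\}$. If $\vol(v)>0$ this filtration is admissible, by Chevalley's lemma, because the completion of $R$ is a domain. By Izumi's theorem \cite{R}, any two elements of $\Div_x$ are bounded on $R$ by multiples of each other and have positive volume.

\begin{lem}\label{joint}
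Let $F,G$ be admissible filtrations. There is a sequence $(a_j,b_j)$ in $\R^2$ such that the colengths of
\[
F^s,\qquad G^t,\qquad F^s+G^t,\qquad \sum_{\theta s+\theta't\ge\lambda}F^s\cap G^t\quad(\theta,\theta'>0)
\]
are the numbers of indices $j$ satisfying, respectively, $a_j<s$; $b_j<t$; both of these; $\theta a_j+\theta'b_j<\lambda$.
\end{lem}
\begin{proof}
List $(a,b)$ with multiplicity $\dim_k\operatorname{gr}_F^a\operatorname{gr}_G^bR$. By admissibility each count is finite and can be made in $R/\m^N$ for $N$ large. This space has a basis adapted to both filtrations.
\end{proof}

We write norms on $K$-vector spaces additively, with the same letter as the underlying valuation. All our norms have an orthogonal basis. Gaussian elimination shows that this property passes to subspaces and quotients, and that the induced norms on determinants are compatible with exact sequences. The value of $z_1\wedge\dots\wedge z_m$ is at least the sum of the values of the $z_i$, with equality for an orthogonal basis.

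\section{The log discrepancy of a real valuation}\label{disc}

We extend $A$ to all valuations, in the manner of Temkin's K\"ahler seminorm \cite{Te} (cf.\ \cite{Ca} for a different construction). We then show that the extension is determined by divisors.

A \emph{$p$-basis} is a tuple $f=(f_1,\dots,f_n)$ in $K$ with $df=df_1\wedge\dots\wedge df_n\ne0$. Put $\dlog f=df/(f_1\cdots f_n)$ and
\[
u_f=\sigma/(\dlog f)^r\in K^\times,\qquad A_f(v)=v(u_f)/r,\qquad A(v)=\sup_fA_f(v).
\]
Multiplying the $f_i$ by $p$-th powers does not change $u_f$, so we may take them in $\mathcal O(X)$. For $w=c\cdot\operatorname{ord}_E$ we recover the previous definition. In fact $\dlog f$ has at most a simple pole along $E$, and the pole is present if $f$ consists of a uniformizer and lifts of a $p$-basis of $k(E)$. We call such an $f$ \emph{adapted} to $w$. In general we put $A_\Delta(v)=A(v)-v(\Delta)$, and $\hvol(v)=\infty$ if $A(v)=\infty$.

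Let $\tau:K\to K[[y_1,\dots,y_n]]$ be the Taylor homomorphism, given by $\tau(f_i)=f_i(1+y_i)$ and $\tau(g)\equiv g$ modulo $(y)$. Write $\tau(g)=\sum_\beta\tau_\beta(g)y^\beta$.

\begin{lem}\label{taylor}
Suppose $A(v)\le A_f(v)+\gamma$, and let $g\in K^\times$.
\begin{enumerate}
\item For a power $q$ of $p$, the components of $g$ in $K=\bigoplus_{0\le\alpha_i<q}K^qf^\alpha$ have value at least $v(g)-n(q-1)\gamma$.
\item $v(\tau_\beta(g))\ge v(g)-np\gamma|\beta|$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\partial_i=f_i\,\partial/\partial f_i$. If $\partial_ig\ne0$, replacing $f_i$ by $g$ changes $A_f(v)$ by $-v(\partial_ig/g)$. Hence $v(\partial_ig)\ge v(g)-\gamma$. The projector onto $K^pf^\alpha$ is $\prod_i(1-(\partial_i-\alpha_i)^{p-1})$, which gives (1) for $q=p$. Passing from $q$ to $pq$ loses a further $qn(p-1)\gamma$, so (1) follows by induction.

For (2), let $\beta\neq0$ and choose $q$ with $\max\beta_i<q\le p|\beta|$. Then $\tau_\beta$ acts on $K^qf^\alpha$ as multiplication by the integer $\binom\alpha\beta$, and we apply (1).
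\end{proof}

\begin{prop}\label{approx}
Let $A(v)<\infty$, let $G\subset K^\times$ be finite and let $\eta>0$. There is a divisorial valuation $w$ with $A(w)<A(v)+\eta$ such that, for all $g\in G$, the numbers $w(g)$ and $v(g)$ differ by less than $\eta$ and have the same sign (positive, zero or negative).
\end{prop}
\begin{proof}
We may assume that $G$ contains some $g_0$ with $v(g_0)>0$. First we ignore the condition on $A$. Add to $G$ finitely many elements $g^N/g_0^i$ whose signs determine the ratios $v(g)/v(g_0)$ to the required precision. Take a normal projective model on which all elements of $G$ define morphisms to ${\bf P}^1$. A divisorial valuation $u$ with the same centre as $v$ on this model, scaled so that $u(g_0)=v(g_0)$, has the required values and signs.

Now fix a small $\gamma>0$ and choose $f$ with $A(v)\le A_f(v)+\gamma$. Write $K=k(f)(\zeta)$ with $\zeta\neq0$ a simple root of an irreducible polynomial $P(f,T)$. Add $u_f$, $\zeta$, the $f_i$ and $P_T(f,\zeta)$ to $G$. Write each element of $G$ as a quotient of polynomials $Q(f,\zeta)$. Let $\mathcal Q$ be the finite set of polynomials used, together with the variables and $P_T$.

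For a valuation $u$ on $K$, let $u_\delta$ be the Gauss extension to $K(y)$ with $u_\delta(y_i)=\delta$. Take $\delta=(np+1)\gamma$ and put $\tilde f_i=f_i(1+y_i)$. By Lemma~\ref{taylor}, each $\tau(g)$ converges for $v_\delta$, and $v_\delta(\tau(g)-g)>v(g)$. So for any $\Lambda$, a sufficiently long truncation $z\in K[y]$ of $\tau(\zeta)$ satisfies
\begin{equation}\label{newton}
v_\delta(P(\tilde f,z))>\Lambda,\qquad v_\delta\bigl(Q(\tilde f,z)-Q(f,\zeta)\bigr)>v(Q(f,\zeta))\quad(Q\in\mathcal Q).
\end{equation}
These strict inequalities involve only finitely many elements of $K$. By the first paragraph they remain true for $u_{\delta'}$, with $u$ divisorial and as close to $v$ as we wish on $G$ and on the $Q(f,\zeta)$, and with $\delta'\in\Q\cdot u(K^\times)$ close to $\delta$.

Let $L$ be the completion of $K(y)$ for the divisorial valuation $u_{\delta'}$. If $\Lambda$ is large compared with the numbers $|v(Q(f,\zeta))|$, Newton's method gives a root $z'\in L$ of $P(\tilde f,T)$ for which the second inequalities in \eqref{newton} still hold. Embed $K$ in $L$ by $f\mapsto\tilde f$, $\zeta\mapsto z'$, and let $w$ be the induced valuation. It agrees with $u$ on $G$. It is a non-trivial restriction of a divisorial valuation of $K(y)(z')$, hence divisorial by Abhyankar's inequality.

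The continuous derivations $(1+y_i)\partial/\partial y_i$ of $L$ lower values by at most $\delta'$, and they induce $\partial_i$ on the image of $K$. For any $p$-basis $g$ we therefore have
\[
A_g(w)=A_f(w)-w\bigl(\det(\partial_ig_j/g_j)\bigr)\le A_f(w)+n\delta'.
\]
Since $u_f\in G$ and $\gamma$ is arbitrarily small, the proposition follows.
\end{proof}

Thus $A$ is the largest lower semicontinuous extension of the usual log discrepancy. The sign condition shows that if $v$ is centred at $x$, or on $X$, we may require the same of $w$. In particular \eqref{klt} extends to all valuations centred at $x$, and so does the inequality $\lct(I)\,v(I)\le A_\Delta(v)$.

Apply the last inequality to $I=\fa_s(v)$ and use \eqref{mult}. Together with the obvious bound $\vol(w)\le e(I)/w(I)^n$, this extends a formula of Liu \cite{Liu}:
\begin{equation}\label{liu}
\hvol(x):=\inf_v\hvol(v)=\inf_I\,\lct(I)^ne(I).
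\end{equation}

Fix once and for all a non-zero $h_0\in\m\cap\mathcal O(X)$ such that $X$ is smooth and $d$ is invertible where $h_0\ne0$.

\begin{cor}\label{cover}
Let $I$ be $\m$-primary and let $\eta>0$. There is a finite set $\mathcal B$ of $p$-bases such that
\[
\max_{f\in\mathcal B}A_f(w)>\lct(I)\,w(I)+w(\Delta)-\eta\,w(h_0)\qquad(w\in\Div_x).
\]
\end{cor}
\begin{proof}
Identify $I$ with $I\cap\mathcal O(X)$. The semivaluations $v:\mathcal O(X)\to[0,\infty]$ which are trivial on $k$ and satisfy $v(h_0)=1$ form a compact space. The functions $v(I)$ and $v(\Delta)$ are finite and continuous on it. So it suffices to find, for each $v$, a $p$-basis $f$ satisfying the inequality at $v$ and such that $u_f$ has a denominator of finite value. The inequality then holds near $v$.

If $v$ is a valuation, Proposition~\ref{approx} gives $A_\Delta(v)\ge\lct(I)v(I)$. Here we use log canonicity for the divisors whose centre is not $x$. Hence such an $f$ exists. Otherwise $\fp=v^{-1}(\infty)$ is a non-zero prime at which $X$ is smooth. Choose \'etale coordinates $f$ at $\fp$ with $f_1\in\fp$. Then $u_f$ is $(f_1\cdots f_n)^r$ times a unit at $\fp$, so $A_f(v)=\infty$.
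\end{proof}

\section{The Frobenius module and its determinant}\label{frob}

In this section we compare the colengths of valuation ideals at levels $t$ and $pt$. We put
\[
M=(R^{1/p})^{\oplus2r},\qquad\rho=2rp^n=\operatorname{rank}M,\qquad\kappa=\frac{p-1}{2p}.
\]
A valuation $w$ extends uniquely to $K^{1/p}$, and so gives a norm on $M\otimes K$. A $p$-basis $f$ gives a basis $e_f$ of $M\otimes K$, made of $2r$ copies of $(f^{\alpha/p})_{0\le\alpha_i<p}$. This basis is orthogonal when $f$ is adapted to $w$.

\begin{lem}\label{det}
There is an isomorphism $D:\det(M\otimes K)\to K$ which identifies $\det M_\fp$ with $R_\fp$ for all primes $\fp$ of height one, and such that for all $f$ and $w$
\[
\sum_{z\in e_f}w(z)-w\bigl(D(\wedge e_f)\bigr)=\kappa\rho\,A_f(w).
\]
\end{lem}
\begin{proof}
Let $\nu=p^n-p^{n-1}$ and let $\mathcal C$ be the Cartier operator. A non-zero rational $n$-form $\omega$ gives a $K$-bilinear form $(a,b)\mapsto\mathcal C(a^pb^p\omega)/\omega$ on $K^{1/p}$. We claim that its discriminant in the basis $(f^{\alpha/p})$ is $\pm(df/\omega)^\nu$.

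For $\omega=\dlog f$, the $(\alpha,\beta)$ entry is $f^{(\alpha+\beta)/p}$ if $p$ divides $\alpha+\beta$, and zero otherwise. So the discriminant is $\pm(f_1\cdots f_n)^\nu$. Replacing $\omega$ by $g\omega$ multiplies it by $g^{-p^n}N_{K^{1/p}/K}(g^{1/p})=g^{-\nu}$. This proves the claim.

Taking $r$-th powers, we obtain an isomorphism $D$ with $D(\wedge e_f)=\pm((df)^r/\sigma)^\nu$ for all $f$. If $f$ is a system of \'etale coordinates at $\fp$, then $e_f$ is a basis of $M_\fp$ and $(df)^r/\sigma$ is a unit at $\fp$. Finally $\sum_{z\in e_f}w(z)=r\nu\sum_i w(f_i)$. The left side of the formula is therefore $\nu w(u_f)=r\nu A_f(w)$, and $r\nu=\kappa\rho$.
\end{proof}

Let $W$ be a non-empty family of elements of $\Div_x$ with $\inf_Ww(\m)>0$. For a function $t$ on $W$ which is bounded above, and an ideal $\fb$, we write
\begin{gather*}
R(t)=\{g\in R:w(g)\ge t(w)\text{ for all }w\in W\},\\
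\ell(t)=\dim_kR/R(t),\qquad\ell_\fb(t)=\dim_kR/(\fb+R(t)).
\end{gather*}
We denote the function $w\mapsto w(g)$ by $[g]$.

\begin{prop}\label{sandwich}
Let $\mathcal B$ be a finite non-empty set of $p$-bases. There are non-zero elements $g_1,\dots,g_N\in R$, an ideal $\fb$ contained in no prime of height at most one, a non-zero $h_1\in\fb$, and functions $\chi_1,\dots,\chi_\rho$, $\psi_1,\dots,\psi_{N-\rho}$ on $\Div_x$, all $\ge-[h_1]$, with the following properties. Setting $\varphi_j=[g_j]/p$, one has
\begin{equation}\label{deg}
\kappa\rho\max_{f\in\mathcal B}A_f\ \le\ \sum_j\varphi_j-\sum_i\psi_i\ \le\ \kappa\rho A\ =\ \sum_i\chi_i,
\end{equation}
and for all $W$ and $t$
\begin{align}
2r\,\ell(pt)&\ge\sum_i\ell(t-\chi_i)-\ell_\fb(t+[h_1]),\label{L}\\
2r\,\ell(pt)&\le\sum_j\ell(t-\varphi_j)-\sum_i\ell(t-\psi_i)+\ell_\fb(t+[h_1]).\label{U}
\end{align}
\end{prop}
\begin{proof}
Let $E$ be a finitely generated torsion free module of rank $m\geq1$ whose determinant has trivial divisor class. Suppose that for each $w$ we are given a norm on $E\otimes K$ which is non-negative on $E$. Let $\deg_wE$ be the value of an element generating $\det E$ at all primes of height one. Define $E(t)$ in the same way as $R(t)$.

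By Bourbaki's theorem \cite[VII, \S4, no.~9]{Bo}, $E$ has a free submodule $Rz_1\oplus\dots\oplus Rz_{m-1}$ with quotient isomorphic to an ideal. The class of this ideal is trivial. So we can choose $z_m\in E\otimes K$ such that the quotient is $\fb_Ez_m$, where the ideal $\fb_E$ lies in no prime of height one. Let $\xi_i(w)$ be the value of $z_i$ for the quotient norm modulo $z_1,\dots,z_{i-1}$. Then $\sum\xi_i(w)=\deg_wE$, and $\xi_i\ge-[h_1]$ for any non-zero $h_1\in\fb_E$. The graded pieces of $E(t)$ for this flag are contained in the $R(t-\xi_i)z_i$. Hence
\begin{equation}\label{flag}
\dim_kE/E(t)\ge\sum_i\ell(t-\xi_i)-\ell_{\fb_E}(t+[h_1]).
\end{equation}

For $E=M$ the left side is $2r\ell(pt)$, and Lemma~\ref{det} with an adapted basis gives $\deg_wM=\kappa\rho A(w)$. This yields the $\chi_i$ and \eqref{L}.

Next, take the members of $\mathcal B$ in $R$. Choose generators $g_1^{1/p},\dots,g_N^{1/p}$ of $M$, each lying in one summand, which include the bases $e_f$ for $f\in\mathcal B$. Give $K^N$ the norm for which the standard basis is orthogonal with values $\varphi_j(w)$. Let $E$ be the kernel of $R^N\to M$, with the induced norms. Since $R^N(t)$ maps into $M(t)$,
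\[
2r\,\ell(pt)\le\sum_j\ell(t-\varphi_j)-\dim_kE/E(t).
\]
So \eqref{flag} yields the $\psi_i$ and \eqref{U}. We take for $\fb$ the product of $\fb_M$ and $\fb_E$.

Finally, $\sum\varphi_j-\sum\psi_i$ is the degree of $M$ for the quotient norm. The quotient norm is at most the original one, and the two agree on the generators. Hence \eqref{deg} follows from Lemma~\ref{det}.
\end{proof}

\section{Filtrations defined by two valuations}\label{two}

We fix $v_1,v_2\in\Div_x$ and put $S=A(v_1)+A(v_2)$. Consider the multiplicative filtration
\[
\mathcal F^\lambda=\sum_{s_1+s_2\ge\lambda}\fa_{s_1}(v_1)\cap\fa_{s_2}(v_2).
\]
Its multiplicity is positive, by Izumi's theorem.

\begin{prop}\label{upper}
As $\ep\to0$, one has $\ep^nZ_{\mathcal F}(\ep)\le e(\mathcal F)(1+S\ep/2)+O(\ep^2)$.
\end{prop}
\begin{proof}
Apply Proposition~\ref{sandwich} with $\mathcal B$ containing bases adapted to $v_1$ and to $v_2$. Then \eqref{deg} consists of equalities at both valuations. For $W=(v_1,v_2)$, a function is a pair $t=(t_1,t_2)$. Let $\ell_i(t_i)$ be the colength of $\fa_{t_i}(v_i)$. Then
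\[
\ell^+(t)=\ell_1(t_1)+\ell_2(t_2)-\ell(t)
\]
is the colength of $\fa_{t_1}(v_1)+\fa_{t_2}(v_2)$. By Lemma~\ref{joint},
\begin{equation}\label{laplace}
\ep^2\iint\ell^+(t)\,e^{-\ep(t_1+t_2)}dt=\sum_je^{-\ep(a_j+b_j)}=Z_{\mathcal F}(\ep).
\end{equation}

Define two operators on functions $H$ of $t$ by
\[
\mathcal UH(t)=\sum_jH(t-\varphi_j)-\sum_iH(t-\psi_i),\qquad\mathcal LH(t)=\sum_iH(t-\chi_i).
\]
Use \eqref{L} for $v_1$ and $v_2$ separately, and \eqref{U} for the pair. Since $\dim R/\fb\le n-2$, we get
\[
2r\,\ell^+(pt)\ge\mathcal U\ell^+(t)-(\mathcal U-\mathcal L)\ell_1(t_1)-(\mathcal U-\mathcal L)\ell_2(t_2)-O\bigl((1+|t|)^{n-2}\bigr).
\]
Multiply by $\ep^2e^{-\ep(t_1+t_2)}$ and integrate over $[-c,\infty)^2$, where $c$ exceeds the absolute values of all the shifts. A shift multiplies a Laplace transform by an exponential. By \eqref{deg} and \eqref{laplace}, the first term on the right therefore gives
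\[
\bigl(\rho-\kappa\rho S\ep+O(\ep^2)\bigr)Z_{\mathcal F}(\ep).
\]
The operators $\mathcal U$ and $\mathcal L$ have the same signed number of terms and the same signed sum of shifts. So each of the next two terms gives $O(\ep^2)\cdot O(\ep^{-n})$. The last term also gives $O(\ep^{2-n})$, and the left side gives $2rZ_{\mathcal F}(\ep/p)$. Thus the bounded function $Y(\ep)=\ep^nZ_{\mathcal F}(\ep)$, $0<\ep\le1$, satisfies
\[
Y(\ep/p)\ge(1-\kappa S\ep)Y(\ep)-O(\ep^2).
\]
We iterate, noting that $\sum_{j\ge0}\kappa p^{-j}=1/2$. This gives $e(\mathcal F)\ge(1-S\ep/2)Y(\ep)-O(\ep^2)$.
\end{proof}

\section{Filtrations defined by infinitely many valuations}\label{many}

This section is devoted to the proof of \eqref{eq0}. We keep the notations of \S\ref{two} and put
\[
W_\infty=\{w\in\Div_x:w\ge v_1+v_2\text{ on }R\}=\{w\in\Div_x:w(\mathcal F)\ge1\}.
\]
On this set $w(\m)$ is bounded away from zero. Every element of $\Div_x$ has a multiple in $W_\infty$, by Izumi's theorem. Hence, for $W=W_\infty$ and constant $s$, the ideal $R(s)$ is $\tilde{\mathcal F}^s$.

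For a non-empty $W\subset W_\infty$ and a function $\varphi$ on $W$ which is bounded below, let $Z(\varphi;\ep)$ be the Hilbert series of the admissible filtration $s\mapsto R(s-\varphi)$. We write $Z(\varphi)$ when $\ep$ is fixed, and put $\Theta(\varphi)=Z(\varphi)-Z(0)$.

\begin{lem}\label{convex}
\begin{enumerate}
\item $\Theta$ is non-increasing and convex. In particular, $\sum\xi_i\le0$ implies $\sum\Theta(\xi_i)\ge0$.
\item For each non-zero $g\in R$ there is a constant $c$, independent of $W$, with the following property. If $C\ge1$, $[g]\le C$ on $W$, $\ep\le1/C$ and $0\le\theta\le1$, then
\[
\Theta(-\theta[g])\le c\,\theta\,\ep^{1-n},\qquad\Theta(\theta[g])+\Theta(-\theta[g])\le c\,C\ep^{2-n}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) Monotonicity is clear. For $\theta,\theta'>0$ with $\theta+\theta'=1$ we have
\[
R(s-\varphi)\cap R(t-\varphi')\subset R(\theta s+\theta't-\theta\varphi-\theta'\varphi').
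\]
By Lemma~\ref{joint},
\[
Z(\theta\varphi+\theta'\varphi')\le\sum_je^{-\ep(\theta a_j+\theta'b_j)}\le\theta Z(\varphi)+\theta'Z(\varphi').
\]

(2) By convexity it suffices to treat $\theta=1$. Multiplication by $g$ shows that
\begin{equation}\label{slice}
\ell(t)-\ell(t-[g])=\ell_{gR}(t).
\end{equation}
Let $Z_g$ be defined like $Z$, with $\ell_{gR}$ in place of $\ell$. Then $\Theta([g])=-Z_g(0)$ and
\[
\Theta(-[g])=Z_g(-[g])\le Z_g(-C)=e^{\ep C}Z_g(0).
\]
Since $\dim R/gR\le n-1$, we have $Z_g(0)=O(\ep^{1-n})$, uniformly in $W$.
\end{proof}

The functions $[g]$ need not be bounded on $W_\infty$, so we have to truncate. Given a non-zero $h\in\m$, let
\[
W_C=\{w\in W_\infty:w(h)\le C\},
\]
which is non-empty for large $C$. Let $e_C$ be the multiplicity of the filtration $R(s)$ defined by $W_C$.

\begin{lem}\label{trunc}
$e(\mathcal F)-e_C\le o(1/C)$ as $C\to\infty$.
\end{lem}
\begin{proof}
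For integers $j\ge0$, let $H(s,j)$ and $H_C(s,j)$ be the values of $\ell(s-j[h])$ for $W_\infty$ and for $W_C$. By \eqref{slice} they are convex in $j$, with successive differences $O(s^{n-1})$. They agree when $jC\ge s$, because the valuations outside $W_C$ then impose no condition. For $j=\lceil s/C\rceil$ we get
\[
H_C(s,0)\ge2H(s,j)-H(s,2j).
\]
Along some sequence $s\to\infty$, the functions $t\mapsto n!\,H(s,\lceil ts\rceil)/s^n$ converge locally uniformly to a convex Lipschitz function $\Phi$ on $[0,\infty)$. We have $\Phi(0)=e(\tilde{\mathcal F})=e(\mathcal F)$. Hence
\[
e(\mathcal F)-e_C\le\Phi(0)-2\Phi(1/C)+\Phi(2/C).
\]
This is $o(1/C)$, because $\Phi$ has a finite right derivative at $0$.
\end{proof}

\begin{thm}\label{sum}
Let $(X,\Delta)$ be log canonical and let $v_1,v_2$ be real valuations centred at $x$. If an $\m$-primary ideal $I$ is generated by elements $g$ with $v_1(g)+v_2(g)\ge1$, then
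\[
\lct(I)\le A_\Delta(v_1)+A_\Delta(v_2).
\]
\end{thm}
\begin{proof}
By Proposition~\ref{approx}, followed by a rescaling arbitrarily close to $1$, we may assume that $v_1$ and $v_2$ are divisorial. Put $\Lambda=\lct(I)+v_1(\Delta)+v_2(\Delta)$, and suppose that $\Lambda>S$.

Let $0<\eta\le1/(\kappa\rho)$, to be chosen below, and take $\mathcal B$ as in Corollary~\ref{cover}. For $w\in W_\infty$ we have $w(I)\ge1$ and $w(\Delta)\ge v_1(\Delta)+v_2(\Delta)$. Hence $\max_{\mathcal B}A_f\ge\Lambda-\eta[h_0]$ on $W_\infty$. Apply Proposition~\ref{sandwich} to $\mathcal B$. By \eqref{deg},
\begin{equation}\label{jensen}
\sum_i\psi_i-\sum_j\varphi_j+\kappa\rho\Lambda-\kappa\rho\eta[h_0]\le0\qquad\text{on }W_\infty.
\end{equation}

Put $h=h_0h_1g_1\cdots g_N$ and work on $W=W_C$, with $C$ large and $\ep\le1/C$. The implied constants below may depend on $\eta$, but not on $C$ or $\ep$. Since $[h_1]\le C$, the Laplace transform of \eqref{U} is
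\[
2r\,Z(0;\ep/p)\le\rho Z(0;\ep)+\sum_j\Theta(\varphi_j)-\sum_i\Theta(\psi_i)+O(\ep^{2-n}).
\]
By \eqref{jensen} and Lemma~\ref{convex}(1),
\[
-\sum_i\Theta(\psi_i)\le\sum_j\Theta(-\varphi_j)+\Theta(\kappa\rho\Lambda)+\Theta(-\kappa\rho\eta[h_0]).
\]
We have $\Theta(\kappa\rho\Lambda)=(e^{-\kappa\rho\Lambda\ep}-1)Z(0;\ep)$, and Lemma~\ref{convex}(2) bounds the other terms. So $Y_C(\ep)=\ep^nZ(0;\ep)$, which is bounded uniformly in $C$, satisfies
\[
Y_C(\ep/p)\le(1-\kappa\Lambda\ep)Y_C(\ep)+c_0\eta\ep+O(C\ep^2).
\]
The constant $c_0$ comes from the fixed element $h_0$, so it does not depend on $\eta$. Iterating, we obtain
\[
e_C\le(1-\Lambda\ep/2)Y_C(\ep)+2c_0\eta\ep+O(C\ep^2).
\]

Since $\mathcal F^s\subset R(s)$, we have $Y_C(\ep)\le\ep^nZ_{\mathcal F}(\ep)$. Proposition~\ref{upper} now gives
\[
e(\mathcal F)-e_C\ge\bigl(3\delta-2c_0\eta-c_1C\ep\bigr)\ep,\qquad\delta=\tfrac16(\Lambda-S)\,e(\mathcal F)>0,
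\]
where $c_1$ is independent of $C$ and $\ep$. Choose $\eta$ with $2c_0\eta\le\delta$, then $\theta\in(0,1]$ with $c_1\theta\le\delta$, and take $\ep=\theta/C$. We find $e(\mathcal F)-e_C\ge\delta\theta/C$ for all large $C$. This contradicts Lemma~\ref{trunc}.
\end{proof}

\section{Existence and uniqueness of the minimizer}

We can now prove the main result. In the existence part we use a generic limit, as Blum does in \cite{B}, and then descend it by means of uniqueness.

\begin{thm}\label{main}
Let $X$ be a normal variety over an algebraically closed field of characteristic $p>0$. Let $K_X$ and $\Delta\ge0$ be $\Q$-Cartier, with $(X,\Delta)$ log canonical near the closed point $x$.
\begin{enumerate}
\item If $\hvol(x)>0$, any two minimizers of $\hvol$ are proportional.
\item If $(X,\Delta)$ is klt at $x$ in the sense of \eqref{klt}, then $\hvol(x)>0$ and a minimizer exists.
\end{enumerate}
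\end{thm}
\begin{proof}
Write $V=\hvol(x)$.

(1) Let $v_1\neq v_2$ be minimizers with $A_\Delta(v_i)=1$, so that $\vol(v_i)=V$. Let $\mathcal G^\lambda$ be generated by the elements $g$ with $v_1(g)+v_2(g)\ge2\lambda$. Theorem~\ref{sum} gives $\lct(\mathcal G^\lambda)\le1/\lambda$. By \eqref{liu} and \eqref{mult}, $V\le e(\mathcal G)$.

Both valuations have positive volume, so Lemma~\ref{joint} applies to them and gives
\[
V-e(\mathcal G)=\lim_{\ep\to0}\frac{\ep^n}2\sum_j\bigl(e^{-\ep a_j/2}-e^{-\ep b_j/2}\bigr)^2.
\]
We may assume that $\alpha=v_1(g)>\beta>v_2(g)$ for some $g\in R$ and some $\beta$. For a positive integer $m$, the number of $j$ with $a_j\ge m\alpha$ and $b_j<m\beta$ is the dimension of the image of $\fa_{m\alpha}(v_1)$ in $R/\fa_{m\beta}(v_2)$. This image contains that of $g^mR$, whose dimension is the colength of $\fa_{m(\beta-v_2(g))}(v_2)$. So there are at least $cm^n$ such indices for large $m$, with $c>0$. For $\ep=1/m$ each contributes at least $(e^{-\beta/2}-e^{-\alpha/2})^2$ to the sum. Hence $e(\mathcal G)<V$, a contradiction.

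(2) Fix a $p$-basis $f$ in $\m\cap\mathcal O(X)$. Let $v$ range over the valuations centred at $x$ with $A_\Delta(v)=1$, and let $c$ denote constants independent of $v$. By \eqref{klt}, $A(v)-A_f(v)\le c$.

Choose a non-zero $h\in R$ with $hR^{1/p}\subset\bigoplus Rf^{\alpha/p}$. Sending $z$ to the coordinates of $hz$ defines a map $R^{1/p}\to R^{\oplus p^n}$ whose image contains $hR^{\oplus p^n}$. By Lemma~\ref{taylor}(1) this map lowers values by at most $c$, and $v(h)\le c$. So the colength $\ell_v(s)$ of $\fa_s(v)$ satisfies $\ell_v(p(s+c))\ge p^n\ell_v(s)$. Iterating gives
\begin{equation}\label{unif}
n!\,\ell_v(s)\le\vol(v)\,(s+2c)^n\qquad(s>0).
\end{equation}
Since $\ell_v(1)\ge1$, we conclude that $V>0$.

If $P$ is a non-zero polynomial over $k$ and $T^\beta$ is one of its monomials of lowest degree, then $\tau_\beta(P(f))$ is $f^\beta$ times a unit of $R$. Lemma~\ref{taylor}(2) gives
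\begin{equation}\label{izumi}
v(P(f))\le c\deg P.
\end{equation}

Take a sequence $v_j$ with $A_\Delta(v_j)=1$ and $\vol(v_j)\to V$. By \eqref{unif} the colengths $\ell_{v_j}(1)$ are bounded, so $v_j(\m)$ is bounded away from zero. Let $k'$ be the ultrapower of $k$ for a non-principal ultrafilter, and let $(X',\Delta',x')$ be the base change to $k'$. An element $g\in\mathcal O(X')$ is represented by a sequence $(g_j)$ in a finite dimensional subspace of $\mathcal O(X)$. Put $v'(g)=\lim v_j(g_j)$, the limit being taken along the ultrafilter.

A non-zero $g$ is algebraic over $k'(f)$, so it divides a non-zero element of $k'[f]$. Hence $v'(g)<\infty$ by \eqref{izumi}, and $v'$ is a valuation centred at $x'$. Every $p$-basis of $X'$ is represented by a sequence of $p$-bases of $X$, so $A_{\Delta'}(v')\le1$. Modulo a large power of the maximal ideal, $\fa_s(v')$ contains the ultraproduct of the $\fa_s(v_j)$. Thus $\ell_{v'}(s)\le\lim\ell_{v_j}(s)$, and \eqref{unif} gives $\vol(v')\le V$.

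A divisor over $X'$ and an ideal cosupported at $x'$ spread out over a finitely generated $k$-subalgebra of $k'$. On a general closed fibre the log discrepancy, the order of the ideal and its multiplicity are unchanged. So $(X',\Delta')$ is log canonical, and $\hvol(x')\ge V$ by \eqref{liu}. Therefore $v'$ is a minimizer with $A_{\Delta'}(v')=1$. By (1) it is invariant under $\operatorname{Aut}(k'/k)$, so its valuation ideals are defined over $k$. Its restriction $v$ to $K$ then has $\vol(v)=V$ and $A_\Delta(v)\le1$. Hence $v$ is a minimizer.
\end{proof}

In particular the minimizer with $A_\Delta=1$ is fixed by every automorphism of the germ $(X,\Delta,x)$. As in \cite{XZ}, this gives a degree formula.

\begin{cor}
Let $\Delta=0$ and let $X$ be klt at $x$. Let $Y\to X$ be a normal Galois cover of degree $m$ prime to $p$, \'etale in codimension one, with a single point $y$ over $x$. Then $\hvol(y)=m\,\hvol(x)$.
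\end{cor}
\begin{proof}
By tameness, restriction to $K$ preserves the log discrepancies of divisorial valuations. Taking norms of functions, we see that $Y$ is klt at $y$. Pulling back an ideal preserves its threshold and multiplies its multiplicity by $m$. So $\hvol(y)\le m\,\hvol(x)$ by \eqref{liu}.

Conversely, let $w$ be the minimizer on $Y$ and let $v=w|_K$. Then $A(v)\le A(w)$, since $p$-bases of $X$ are $p$-bases of $Y$. As $w$ is invariant, the $i$-th elementary symmetric function of the conjugates of any $g\in\fa_s(w)$ lies in $\fa_{is}(v)$. With $N=m!$, the ideal $\fa_s(w)^N$ is therefore integral over $\fa_{Ns}(v)\mathcal O_{Y,y}$. By \eqref{mult} we get $\vol(w)\ge m\vol(v)$, which gives the opposite inequality.
\end{proof}

\begin{thebibliography}{99}
\bibitem{B} H.~Blum, \emph{Existence of valuations with smallest normalized volume}, Compos. Math. 154 (2018).
\bibitem{BLQ} H.~Blum, Y.~Liu, L.~Qi, \emph{Convexity of multiplicities of filtrations on local rings}, Compos. Math. 160 (2024).
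\bibitem{BHJ} S.~Boucksom, T.~Hisamoto, M.~Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017).
\bibitem{Bo} N.~Bourbaki, \emph{Alg\`ebre commutative}, Chapitre VII, Hermann, 1965.
\bibitem{Ca} E.~Canton, \emph{Berkovich log discrepancies in positive characteristic}, Pure Appl. Math. Q. 16 (2020).
\bibitem{Cu} S.~D.~Cutkosky, \emph{Asymptotic multiplicities of graded families of ideals and linear series}, Adv. Math. 264 (2014).
\bibitem{HW} N.~Hara, K.-i.~Watanabe, \emph{F-regular and F-pure rings vs. log terminal and log canonical singularities}, J. Algebraic Geom. 11 (2002).
\bibitem{HMM} C.~Huneke, M.~McDermott, P.~Monsky, \emph{Hilbert--Kunz functions for normal rings}, Math. Res. Lett. 11 (2004).
\bibitem{Ku} K.~Kurano, \emph{The singular Riemann--Roch theorem and Hilbert--Kunz functions}, J. Algebra 304 (2006).
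\bibitem{Li} C.~Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. 289 (2018).
\bibitem{Liu} Y.~Liu, \emph{The volume of singular K\"ahler--Einstein Fano varieties}, Compos. Math. 154 (2018).
\bibitem{Q} L.~Qi, \emph{Stable degeneration and birational geometry}, arXiv:2604.07255.
\bibitem{R} D.~Rees, \emph{Izumi's theorem}, in Commutative Algebra (Berkeley, 1987), Springer, 1989.
\bibitem{Te} M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in Nonarchimedean and Tropical Geometry, Springer, 2016.
\bibitem{X} C.~Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. 191 (2020).
\bibitem{XZ} C.~Xu, Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021).
\end{thebibliography}

\end{document}
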